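\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\End}{End}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf A Lower Bound on the Density of Sphere Packings\\
via Affine Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using lattices invariant under products of finite affine groups, we show
that in every sufficiently large dimension $n$ some lattice sphere packing
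has density at least $n^{2+c/(\log\log n)^3}\,2^{-n}$. The best previous
bound, for lattice and for arbitrary packings alike, was
$c\,n^2\log\log n\;2^{-n}$. The improvement exceeds every power of $\log n$,
and so disproves Venkatesh's conjecture that lattice packings have density
at most $n^2(\log n)^{O(1)}\,2^{-n}$.
\end{abstract}

\section{Introduction}

The density of a packing of equal spheres in $\R^n$ is the proportion of
space that the spheres occupy. We write $\Delta_n$ for the supremum of this
quantity, and $\Delta_n^L\le\Delta_n$ for the supremum over packings whose
centers form a lattice. The Minkowski--Hlawka theorem gives
$\Delta^L_n\ge 2^{1-n}$. Rogers~\cite{Rogers} gained a factor linear in $n$,
and Ball~\cite{Ball}, among others, raised the constant. Krivelevich, Litsyn,
and Vardy~\cite{KLV} proved $\Delta_n\ge 0.01\,n2^{-n}$ by graph theory, an
approach that Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} carried
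to $(\frac12-o(1))\,n\log n\,2^{-n}$. Venkatesh~\cite{Venkatesh} used
cyclotomic symmetries to get $\Delta_n^L\ge c\,n\log\log n\,2^{-n}$ for
infinitely many $n$, and Klartag~\cite{Klartag} proved
$\Delta_n^L\ge c\,n^22^{-n}$ for all $n$ by deforming an ellipsoid at random.
The combination of these two ideas yields
$\Delta_n^L\ge c\,n^2\log\log n\,2^{-n}$, the best bound to date. It is due to
Abuya, Gargava, and Zhao~\cite{AGZ} for infinitely many $n$, and to Gargava,
Gr\"obner, and Simkin~\cite{GGS} for all large $n$. As recorded
in~\cite{AGZ}, Venkatesh has conjectured that
$\Delta_n^L\le n^2(\log n)^{O(1)}2^{-n}$. Our result shows that this is false.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for all sufficiently large $n$,
\[
\Delta_n\ \ge\ \Delta_n^L\ \ge\
n^2\exp\left(\frac{c\log n}{(\log\log n)^3}\right)2^{-n}.
\]
\end{theorem}

The new factor is still $n^{o(1)}$: we do not gain a fixed power of $n$. Also,
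unlike~\cite{KLV}, we make no claim about the complexity of describing the
packing.

As in~\cite{Venkatesh,AGZ}, we use lattices invariant under a finite group
$G$, so that a whole orbit of vectors imposes a single constraint on an
invariant ellipsoid. Symmetry also reduces the number of degrees of freedom,
and for the cyclic groups used so far the net gain is of order $\log\log n$.
We use nonabelian groups whose action is not free. The difficulty is that the
idempotents of $\Q G$ then cut out sublattices that may be too dense. For
cyclic groups there are finitely many such sublattices, and in~\cite{GGS}
their determinants are computed from resultants. From that paper we take the
form of the condition that these determinants must satisfy, the rescaling of
isotypic components, and the padding by trivial summands to reach every
dimension. Our groups have infinitely many idempotents, and most of the
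work goes into a lower bound on the determinant that holds for all of them.

Logarithms are natural, $c$ and $C$ denote positive absolute constants that
may change from line to line, and $\phi(t)=t\log(1/t)$.

\section{Gaussian proof of a Klartag-type bound}\label{sec2}

First, let us fix some notation. The \emph{determinant} of a lattice is its
Gram determinant, that is, the square of its covolume. A \emph{$G$-lattice}
is a lattice $M$ in a Euclidean space $M_\R$, with an isometric action of $G$
that preserves $M$. A \emph{projection} is an element $\Pi\in\Q G$ with
$\Pi^2=\Pi=\Pi^*$, where $g^*=g^{-1}$. Every left or right ideal of $\Q G$ is
generated by a unique projection. A subgroup $J$ gives the projection
$e_J=|J|^{-1}\sum_{g\in J}g$. For $a\in\R G$, put
$\tau_M(a)=\tr(a|M_\R)/\rk M$, and define
\[
D_M(\Pi)=\frac{\log\det(M\cap\Pi M_\R)}{\rk M},\qquad
F_M(\Pi)=D_M(\Pi)-\phi(\tau_M(\Pi)),\qquad
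R(M)=\sum_{g\in G}\tau_M(g)^2 .
\]
Permutation lattices such as $\Z G$ carry the standard inner product. The
positive integer $\hgt\Pi=\det(\Z G\cap\Pi\,\R G)$ is the \emph{height} of
$\Pi$. The coefficients of $\Pi$ lie in $[-1,1]$ and, by Cramer's rule, have
denominator dividing $\hgt\Pi$. Hence at most $(3t)^{|G|}$ projections have
height~$t$.

\begin{proposition}\label{transfer}
Let $n$ be sufficiently large and $|G|\le n^{1/100}$. Let $M$ be a
$G$-lattice of determinant $1$ and rank at most $|G|^2$, such that $M_\R$
contains the regular representation and $\tau_M(g)\ge0$ for all $g\in G$.
Suppose that every projection $\Pi\ne0,1$ satisfies
\begin{equation}\label{hyp}
F_M(\Pi)\ \ge\ |G|^{-4}(1+\log\hgt\Pi).
\end{equation}
Then $\Delta_n^L\ge c\,R(M)\,n^2(\log n)^{-4}\,2^{-n}$.
\end{proposition}

For the trivial group this is Klartag's bound up to logarithms. As
in~\cite{Klartag}, the gain in volume comes from the concavity of $\log\det$.
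Since we can afford the logarithms, we replace his stochastic process by a
single Gaussian matrix and \v{S}id\'ak's inequality, in the manner of the
partial coloring arguments of Gluskin and Giannopoulos
(see~\cite{Giannopoulos}). Our random lattices are lifts of random codes;
compare~\cite{GS}.

\begin{proof}
Write $n=r\rk M+n_0$ with $0\le n_0<\rk M$, so that $r>|G|$. Let
$\Lambda_0=M^r\oplus\Z^{n_0}\subset\R^n$, with $G$ acting trivially on
$\Z^{n_0}$. Then $R=R(\Lambda_0)$ satisfies $1\le R\le|G|$ and $R\ge R(M)/4$.
Let $\rho$ be the radius of a ball of volume $1/20$, and set
\[
s(x)=1-\frac{\rho^2}{|x|^2},\qquad \kappa=n^{-1/4},\qquad
V=\frac{n^2R}{\log^4n},\qquad
v=\Bigl(1+\frac1{\log n}\Bigr)\frac{8\log V}{n^2}.
\]
The set $\{s(x)\le s\}$ is a ball of volume $(1-s)^{-n/2}/20$. We denote the
ball $\{s(x)\le\kappa\}$ by~$B$.

\medskip\noindent\emph{A random invariant lattice.}
Let $d_\chi$ be the degree of an irreducible complex character $\chi$, and let
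$m_\chi\ge rd_\chi$ be its multiplicity in $\Lambda_0$. For a prime $q$, let
$S_q$ be the central element of $\R G$ that acts on the $\chi$-component by
$q^{-d_\chi/m_\chi}$. If a projection $\Pi$ has rank $k_\chi$ in the
representation $\chi$, then $k(\Pi)=\dim\Q G\Pi$ equals $\sum k_\chi d_\chi$,
and $S_q$ has determinant $q^{-k(\Pi)}$ on $\Pi\R^n$. Choose a homomorphism
$\varphi:\Lambda_0\to\F_q$ uniformly at random and put
\[
\Lambda=S_q\,\{x\in\Lambda_0:\ \varphi(gx)=0\text{ for all }g\in G\}.
\]
This is a $G$-lattice of covolume at most $1$. We let $q\to\infty$ with $n$
fixed, so that $S_q\to0$.

The annihilator of $x\in\Lambda_0$ is $\Q G(1-\Pi_x)$ for some projection
$\Pi_x$. Call $x$ and $S_qx$ \emph{generic} if $\Pi_x=1$; a generic vector has
a free orbit. If $S_qx\in B$, then the vectors $gx$ have coordinates
$O(q^{1/r})$ in a fixed basis of $\Lambda_0$, so all their minors are $o(q)$.
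Their rank modulo $q$ is therefore $k(\Pi_x)$, and $S_qx\in\Lambda$ with
probability $q^{-k(\Pi_x)}$. Passing to the limit in a Riemann sum, we get
\begin{equation}\label{mean}
\limsup_{q\to\infty}\ \mathbb E\sum_{x\in\Lambda\text{ generic}}\psi(x)
\ \le\ \int\psi
\end{equation}
for every Riemann integrable $\psi\ge0$ supported on $B$.

Likewise, for $\Pi\ne0,1$, the expected number of points $S_qx\in\Lambda\cap B$
with $\Pi_x=\Pi$ has upper limit at most
$\operatorname{vol}(B\cap\Pi\R^n)/\operatorname{covol}(\Lambda_0\cap\Pi\R^n)$.
The dimension $u$ of $\Pi\R^n$ is within $n_0$ of $n\tau_M(\Pi)$, and by
Stirling's formula the numerator is at most
$\exp(\frac n2\phi(u/n)+C\kappa n)$. By~\eqref{hyp}, the ratio is at most
\[
\exp\Bigl(-\frac{n-n_0}2F_M(\Pi)+C\kappa n\Bigr)\ \le\
(e\hgt\Pi)^{-n^{0.9}} .
\]
The sum of these bounds over $\Pi$ tends to $0$ as $n\to\infty$.

To exchange this sum with the limit in $q$, suppose that some $x$ has
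$\Pi_x=\Pi$ and $S_qx\in B$. By semisimplicity, the images of $x$ under a
fixed basis of $\End_G(\Lambda_0)$ span $\Pi\R^n$. These maps commute with
$S_q$, so the covering radius of $S_q(\Lambda_0\cap\Pi\R^n)$ is bounded
independently of $q$ and $\Pi$. The expectation for $\Pi$ is thus
$O(1/\operatorname{covol}(\Lambda_0\cap\Pi\R^n))$, uniformly in $q$ and $\Pi$,
and dominated convergence applies.

Call $x\ne0$ \emph{typical} if $\hat x=x/|x|$ satisfies
$|\langle g\hat x,\hat x\rangle-\tau_{\Lambda_0}(g)|\le n^{-1/10}$ for all $g$.
By concentration of measure on the sphere, the other points of $B$ have volume
at most $C|G|\exp(\kappa n-cn^{4/5})=o(1)$. Moreover,
\[
\int_{0\le s(x)\le\kappa}e^{-s(x)^2/2v}\,dx\ \le\
Cn\int_\R e^{ns/2+ns^2/2-s^2/2v}\,ds\ \le\ CV\sqrt{\log n}.
\]
The ball $\{s(x)\le1/n\}$ has volume less than $1/10$. By~\eqref{mean} and
Markov's inequality, we can therefore fix $\Lambda$ so that every point $x$ of
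$X=\Lambda\cap B\setminus\{0\}$ is generic and typical, has $s(x)>1/n$, and
\begin{equation}\label{sum}
\sum_{x\in X}e^{-s(x)^2/2v}\ \le\ CV\sqrt{\log n}.
\end{equation}

\medskip\noindent\emph{A random invariant ellipsoid.}
The symmetric matrices commuting with $G$ form a space of dimension
\[
N=\frac1{2|G|}\sum_g\bigl((\tr g)^2+\tr g^2\bigr)\ \ge\ \frac{n^2R}{2|G|}.
\]
Let $W$ be a centered Gaussian vector in this space, with variance
$T=4(\log V)/N$ in each direction of unit Hilbert--Schmidt norm. The variance
of $\langle W\hat x,\hat x\rangle$ is
$T|G|^{-1}\sum_g\langle g\hat x,\hat x\rangle^2$. This is always at most $T$,
and it is at most $v$ for typical $x$. Consider the conditions
\begin{equation}\label{slabs}
|\langle W\hat x,\hat x\rangle|\le s(x)\quad(x\in X),\qquad\qquad
|\langle Wy,y\rangle|\le\kappa/2\quad(y\in\mathcal N),
\end{equation}
where $\mathcal N$ is a $\frac14$-net of the unit sphere with at most $9^n$
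points. The second family forces $\|W\|_{\rm op}\le\kappa$. In the first
family we keep one condition for each orbit.

\v{S}id\'ak's inequality~\cite{Sidak} states that centered jointly Gaussian
variables satisfy
$\Pr(|Z_i|\le t_i\text{ for all }i)\ge\prod_i\Pr(|Z_i|\le t_i)$. The product
over $\mathcal N$ is at least $1/2$, because $\kappa^2/T\ge n^{1.4}$. For
$x\in X$ we have $s(x)/\sqrt v\ge c/\sqrt{\log n}$, so the probability
$p_x$ of the condition at $x$ satisfies
\[
-\log p_x\le(1-p_x)/p_x\le C\sqrt{\log n}\;e^{-s(x)^2/2v}.
\]
Each orbit has $|G|$ points. By~\eqref{sum}, then, \eqref{slabs} holds with
probability at least
\[
\tfrac12\exp\bigl(-CV\log n/|G|\bigr)\ \ge\
\tfrac12\exp\bigl(-CN/\log^3n\bigr).
\]
On the other hand, $\tr W^2\le(1-1/\log n)NT$ has probability at most
$\exp(-N/(4\log^2n))$, by the usual $\chi^2$ bound. Hence some $W$
satisfies~\eqref{slabs} and has $\tr W^2\ge4\log V-C$. Changing its sign if
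necessary, we may assume that $\tr W\le0$. Then
\[
\log\det(I+W)\ \le\ \tr W-\tfrac12(1-\kappa)\tr W^2\ \le\ -2\log V+C .
\]
The ellipsoid $\{\langle(I+W)x,x\rangle<\rho^2\}$ thus has volume at least
$cV$. It lies in $B$, and by~\eqref{slabs} it misses $X$. Its half-size copies
centered at the points of $\Lambda$ are disjoint, and a linear map turns them
into a lattice sphere packing of density at least $cV2^{-n}$.
\end{proof}

\section{Near equality in the Hadamard inequality}\label{sec3}

We now need a lattice that satisfies~\eqref{hyp} and has large $R(M)$. Here is
the idea. The Hadamard inequality gives $F_{\Z G}\ge0$ for every group, but
$R(\Z G)=1$. Take instead a group of about $p^2$ affine maps of $\F_p$, and
replace a fraction $\eps$ of its regular representation by the permutation
representation on $\F_p$. Almost every element has one fixed point, and hence
normalized trace $\eps/p$, so $R$ grows to $1+c\eps^2$. Tensoring $k$ such
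lattices gives $R=e^{ck\eps^2}$. The replacement lowers $F(\Pi)$ by at most
about $\eps\log p$ per dimension. For $\eps\approx c/\log p$, this matters
only when the Hadamard inequality is nearly tight, and in this section we show
that $\Pi$ is then essentially supported on a subgroup.

To add one tensor factor at a time, we allow coefficients. Call a $G'$-lattice
$M'$ \emph{good} if $F_{M'}(\Pi)\ge0$ for all projections $\Pi$; its
determinant need not be $1$. Fix a good $M'$ and let $E=M'_\R$. \emph{In this
section and the next, all dimensions, traces, squared Hilbert--Schmidt norms
$\|\cdot\|^2$, and logarithms of determinants are divided by $\rk M'$.}

For a finite set $X$, call a subspace $U\subset E^X$ \emph{admissible} if it
is spanned by vectors of $(M')^X$ and preserved by the diagonal action of
$\End_{G'}(M')$. Put $d(U)=\log\det(U\cap(M')^X)$. By the double centralizer
theorem, the admissible subspaces of $E$ itself are the images of projections,
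so they satisfy $d(U)\ge\phi(\dim U)$.

Given an admissible $U\subset E^X$ and an ordering $x_1,x_2,\dots$ of $X$, let
$U_j$ consist of the vectors of $U$ that vanish at $x_1,\dots,x_{j-1}$. Put
$Y_j=U_j\ominus U_{j+1}$ and $r_j=\dim Y_j$, and ignore the indices with
$r_j=0$. Evaluation at $x_j$ is an injective map $\beta_j:Y_j\to E$. Let
$t_j=\|\beta_j\|^2$; this is at most the trace of the diagonal block at $x_j$
of the orthogonal projection onto $U$. The singular values $w$ of
$\sqrt{r_j/t_j}\,\beta_j$ have mean square $1$. Let $\nu_j$ be the mean of
$(w-1)^2$.

\begin{lemma}\label{filter}
We have $d(U)\ge\sum_jr_j\bigl(\log(1/t_j)+\nu_j\bigr)$.
\end{lemma}

\begin{proof}
The difference $d(U_j)-d(U_{j+1})$ is the logarithm of the determinant of the
projection of $U_j\cap(M')^X$ onto $Y_j$. The map $\beta_j$ sends this lattice
into $M'$, and $\beta_jY_j=\beta_jU_j$ is admissible. The difference is
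therefore at least $\phi(r_j)-\log\det(\beta_j^*\beta_j)$, which equals
$r_j\log(1/t_j)$ plus $r_j$ times the mean of $-\log w^2$. Finally,
$-\log w^2\ge2(1-w)$, and the mean of $2(1-w)$ is $\nu_j$.
\end{proof}

Now let $X=\Gamma$ be a finite group. If $U\subset E^\Gamma$ is admissible and
invariant under right translations, then all diagonal blocks have the same
trace, and Lemma~\ref{filter} gives
\begin{equation}\label{hadamard}
d(U)\ \ge\ |\Gamma|\,\phi(\dim U/|\Gamma|).
\end{equation}
We equip $\R\Gamma\otimes\End E$ with the trace
$\tau(\sum a\otimes x_a)=\tr x_1$ and the norm given by
$\|x\|^2=\tau(x^*x)=\sum\|x_a\|^2$. Let $\Pi=\sum_{a\in\Gamma}a\otimes c_a$ be
a projection in $\Q[\Gamma\times G']$ with $f=\tau(\Pi)=\|\Pi\|^2>0$. Put
$U=\Pi E^\Gamma$, and define the \emph{slack} $\delta\ge0$ by
\[
d(U)=|\Gamma|\,\bigl(\phi(f)+\delta f\bigr).
\]

\begin{lemma}\label{structure}
There is an absolute constant $\delta_0>0$ such that, if $\delta\le\delta_0$,
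then $\Gamma$ has a subgroup $K$ with the following properties:
\begin{itemize}
\item[\rm(i)] $\sum_{a\notin K}\|c_a\|^2\le C\delta f$;
\item[\rm(ii)] for each $a\in K$ there is an orthogonal map $u_a$ of $E$ with
$\|\Pi a-\Pi u_a\|^2\le C\delta f$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $B_g:E\to U$ by $B_gv=\Pi(g\otimes v)$; it is the adjoint of evaluation
at $g$. Then $\sum_gB_gB_g^*=I$ and $\|B_g\|^2=f$, and any two of the $B_g$
differ by a right translation, which is an isometry of $U$. We order $\Gamma$
greedily. Let $t_j(g)$ be the squared norm of the projection of $B_g$ onto
$U_j$, and choose $g_j$ so that $t_j(g_j)$ is the least positive value. Then
$t_j=t_j(g_j)$. Write $t_j=(1-\eta_j)f$, and let $Q_j$ be the projection onto
$Y_j$. By Lemma~\ref{filter} and $\sum_gB_gB_g^*=I$,
\begin{equation}\label{budget}
\sum_jr_j(\eta_j+\nu_j)\le\delta f|\Gamma|,\qquad\qquad
\sum_g\|Q_jB_g\|^2=r_j .
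\end{equation}

We first show that most $B_g$ lie essentially in a single $Y_j$. Call $j$
\emph{poor} if $\eta_j>1/4$, and put
$m_g=f^{-1}\sum_{j\text{ poor}}\|Q_jB_g\|^2$. By~\eqref{budget},
$\sum_gm_g\le4\delta|\Gamma|$. Let $j(g)$ be the first $j$ with
$t_{j+1}(g)<3f/4$. By the greedy rule, every $j>j(g)$ with $Q_jB_g\ne0$ is
poor, and $t_{j(g)}(g)\ge\max(t_{j(g)},3f/4)$. Hence
\[
\|Q_{j(g)}B_g\|^2\ \ge\ \bigl(1-\min(\eta_{j(g)},\tfrac14)-m_g\bigr)f .
\]
In particular, at most $2r_j/f$ elements with $m_g\le1/4$ have $j(g)=j$. Put
$\omega_g=m_g+\eta_{j(g)}+\nu_{j(g)}$ if $m_g\le1/4$, and $\omega_g=1$
otherwise. It follows that
\begin{equation}\label{omega}
\|B_g-Q_{j(g)}B_g\|^2\le\omega_gf,\qquad\qquad
\sum_g\omega_g\le18\,\delta|\Gamma| .
\end{equation}

Next we claim that, with $j=j(g)$, there is a map $Z_g:E\to Y_j$ such that
\begin{equation}\label{flat}
Z_gZ_g^*=Q_j,\qquad\qquad
\bigl\|B_g-\sqrt{f/r_j}\,Z_g\bigr\|\le C\sqrt{\omega_gf}.
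\end{equation}
If $m_g>1/4$, any $Z_g$ with $Z_gZ_g^*=Q_j$ will do. Otherwise, note that
$Q_jB_{g_j}=\beta_j^*$ is at distance $\sqrt{\eta_jf}$ from $B_{g_j}$, and at
distance $\sqrt{\nu_jt_j}$ from $\sqrt{t_j/r_j}$ times a partial isometry of
rank $r_j$. Translating from $g_j$ to $g$ and using~\eqref{omega}, we find
that $Q_jB_g$ is within $C\sqrt{\omega_gf}$ of $\sqrt{f/r_j}$ times a partial
isometry of rank $r_j$. The vector of singular values is $1$-Lipschitz in the
Hilbert--Schmidt norm~\cite{Mirsky}. So replacing the singular values of
$Q_jB_g:E\to Y_j$ by $\sqrt{f/r_j}$ proves~\eqref{flat}.

For $a\in\Gamma$, put
\[
\ell(a)=f^{-1/2}\min_u\|\Pi a-\Pi u\|=f^{-1/2}\min_u\|B_{ag}-B_gu\|,
\]
where $u$ runs over the orthogonal maps of $E$ and $g$ is arbitrary. Then
$\ell(aa')\le\ell(a)+\ell(a')$. If $j(ag)=j(g)$, then $Z_{ag}=Z_gu$ for some
$u$, and so $\ell(a)\le C\sqrt{\omega_g+\omega_{ag}}$. If $j(ag)\ne j(g)$,
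then $Z_{ag}$ and $Z_g$ have orthogonal ranges, and so
$\ell(a)\ge\sqrt2-C\sqrt{\omega_g+\omega_{ag}}$. For each $a$, some $g$ has
$\omega_g+\omega_{ag}\le36\delta$. Thus either $\ell(a)\le C\sqrt\delta$ or
$\ell(a)\ge1$. For small $\delta_0$, the set $K=\{a:\ell(a)<1\}$ is therefore
a subgroup, and (ii) holds.

Finally, fix an absolute constant $\omega>0$ so small that $j(ag)=j(g)$ and
$\omega_g,\omega_{ag}\le\omega$ imply $a\in K$. Put $B'_g=Q_{j(g)}B_g$ if
$\omega_g\le\omega$, and $B'_g=0$ otherwise. The maps $B=(B_g)_g$ and
$B'=(B'_g)_g$ from $E^\Gamma$ to $U$ are contractions, since
$B'B'^*\le\sum_jQ_j$. By~\eqref{omega}, $\|B-B'\|^2\le C\delta f|\Gamma|$. The
$(ag,g)$ block of $B^*B$ is $c_a$, while that of $B'^*B'$ vanishes for
$a\notin K$. As $\|B^*B-B'^*B'\|\le2\|B-B'\|$, we obtain (i).
\end{proof}

We also need to pass from closeness in norm to closeness in rank.

\begin{lemma}\label{rank}
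Let $a\in\Gamma$, and let $U\cap aU$ have codimension $\xi|\Gamma|$ in $U$.
Then
\[
\xi\ \le\ 2\delta f+6\,\|\Pi-a\Pi a^{-1}\|^2 .
\]
\end{lemma}

\begin{proof}
Assume that $\xi>0$, and put $\Sigma=\frac12\|\Pi-a\Pi a^{-1}\|^2$. Over the
nonzero principal angles $\alpha$ between $U$ and $aU$, the mean of
$\sin^2\alpha$ is $\Sigma/\xi$. The sublattices $L_1,L_2$ cut out by $U$ and
$aU$ are isometric, and
\[
\det(L_1\cap L_2)\det(L_1+L_2)=\det L_1\det L_2\prod\sin^2\alpha .
\]
The arithmetic--geometric mean inequality now gives
\[
2d(U)\ge d(U\cap aU)+d(U+aU)+|\Gamma|\,\xi\log(\xi/\Sigma).
\]
We apply~\eqref{hadamard} to the two subspaces on the right, and use
\begin{equation}\label{concave}
\phi(f-\xi)+\phi(f+\xi)\ \ge\ 2\phi(f)-\xi\log4\qquad(0\le\xi\le f),
\end{equation}
which holds by concavity in $\xi$. The result is
$2\delta f\ge\xi\log(\xi/4\Sigma)$. Hence $\xi\le\max(2\delta f,4e\Sigma)$.
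\end{proof}

\section{Adding one affine group}\label{sec4}

Let $A_0$ be a large absolute constant, let $p$ be a prime, and let $h$ be a
divisor of $p-1$ with $2\le h\le p/A_0$. Let $\Gamma$ be the group of maps
$x\mapsto\alpha x+\beta$ of $\F_p$ with $\alpha^h=1$. Denote by $P$ the
subgroup of translations and by $H_x$ the stabilizer of $x$, which is cyclic
of order $h$. We abbreviate $e_{H_x}$ to $e_x$. The projections $e_P$ and
$e_\Gamma=e_Pe_x$ are central. Each element outside $P$ has exactly one fixed
point, and therefore
\begin{equation}\label{frame}
\frac hp\sum_{x\in\F_p}e_x\ =\ 1-e_P+he_\Gamma .
\end{equation}
Let $1/\eps\ge A_0\log p$ be an integer, and define the permutation lattice
\[
M_\Gamma=(\Z\Gamma)^{1/\eps-1}\oplus(\Z^{\F_p})^h ,
\]
in which the second summand has a fraction $\eps$ of the rank.

\begin{proposition}\label{step}
Let $M'$ be good, and let $M=M_\Gamma\otimes M'$. For every projection
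$\Pi\in\Q[\Gamma\times G']$ and every $x\in\F_p$,
\[
F_M(\Pi)+(\log h+C_1)\,\tau_M(\Pi e_P)+\frac{\tau_M(\Pi)}p
\ \ge\ \frac{\eps h}{4p}\,\tau(\Pi e_x),
\]
where $\tau=\tau_{\Z\Gamma\otimes M'}$ and $C_1$ is an absolute constant.
\end{proposition}

It will be essential that $\log h$ appears here with coefficient exactly $1$.

\begin{proof}
We keep the notation $c_a,f,\delta$ of Section~\ref{sec3}; if $f=0$, all terms
vanish. Put $\hat U=\Pi E^{\F_p}$ and
\[
\lambda=\tau(\Pi e_P),\quad z=ph\,\tau(\Pi e_\Gamma),\quad
\zeta=\frac z{pf},\quad \pi_x=h\|\Pi e_x\|^2,\quad
\sigma_x=h\|\Pi(1-e_P)e_x\|^2 .
\]
Here $z$ is the dimension of the space of constant vectors in $\hat U$, and
$\pi_x=h\tau(\Pi e_x)$ is the trace of $\sum_{a\in H_x}c_a$, the diagonal
block at $x$ of the projection onto $\hat U$. We have
$\pi_x=\sigma_x+z/p\le hf$, and in particular $\zeta\le h$. By~\eqref{frame},
every $\Theta\in\R\Gamma\otimes\End E$ satisfies
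\begin{equation}\label{bessel}
\sum_xh\|\Theta(1-e_P)e_x\|^2=p\|\Theta(1-e_P)\|^2\le p\|\Theta\|^2 .
\end{equation}
Thus $\sum_x\sigma_x=p(f-\lambda)$.

For $S\subset\F_p$, let $\pi(S)=\sum_{x\in S}\pi_x$, and let $u(S)$ be the
dimension of the space of vectors of $\hat U$ supported on $S$. Comparing
traces shows that $u(S)\le\pi(S)$. Apply Lemma~\ref{filter} to $\hat U$, with
$\F_p$ ordered by increasing $\pi_x$, and denote the resulting dimensions by
$r_x$. Then $d(\hat U)\ge\sum_xr_x\log(1/\pi_x)$, and the sum of $r_x$ over
$S_t=\{x:\pi_x>tf\}$ is $u(S_t)$. With $\hat f=\dim\hat U/p$ and
$\Psi(t)=t\log(t/f)-t+f\ge0$, this bound reads
\[
d(\hat U)\ge p\bigl(\hat f\log(1/f)+f-\hat f\,\bigr)-\cL,\qquad
\cL=\sum_x\Psi(\pi_x)-\int_0^\infty\bigl(\pi(S_t)-u(S_t)\bigr)\frac{dt}t .
\]
Since $\tau_M(\Pi)=(1-\eps)f+\eps\hat f$ and $\phi(t)\le t\log(1/f)+f-t$ for
all $t\ge0$, it follows that
\begin{equation}\label{FL}
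F_M(\Pi)\ \ge\ (1-\eps)\delta f-\eps\cL/p .
\end{equation}
We shall prove that
\begin{equation}\label{loss}
\cL+\tfrac14\max_x\pi_x\ \le\ z(\log h+C)+C\cE,\qquad\text{where }\
\cE=(p\delta f+p\lambda+f)\log p .
\end{equation}
Together with~\eqref{FL} this gives the proposition. Indeed,
$C\eps\log p\le1/2$ for large $A_0$, while
$\tau_M(\Pi e_P)=(1-\eps)\lambda+\eps z/p$ and $\tau_M(\Pi)\ge f/2$.

We use two elementary facts about $\Psi$. First,
$\Psi(t)/(\sqrt t-\sqrt f)^2$ is at most $C$ for $t\le f$ and at most
$C\log p$ for $t\le pf$. Second, since $\Psi'(t)=\log(t/f)$, Jensen's
inequality gives, for every $S\subset\F_p$,
\begin{equation}\label{shift}
\sum_{x\in S}\bigl(\Psi(\pi_x)-\Psi(\sigma_x)\bigr)\ \le\
\frac zp\sum_{x\in\F_p}\log\Bigl(1+\frac{\sigma_x}f+\zeta\Bigr)
\ \le\ z\log(2+\zeta).
\end{equation}
If $\delta\le\delta_0$, let $K$ be the subgroup given by
Lemma~\ref{structure}.

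\medskip\noindent\emph{Case 1: $\delta>\delta_0$ or $K\supset P$.}
We claim that $\sum_x(\sqrt{\sigma_x}-\sqrt f)^2\le Cp(\delta f+\lambda)$. For
$\delta>\delta_0$ this holds because the sum is at most $2pf$. Otherwise, let
$a\in P$. Then $e_{ax}=ae_xa^{-1}$, and $u_a$ commutes with $\R\Gamma$, so
\[
\sigma_{ax}=h\|\Pi a(1-e_P)e_x\|^2,\qquad
\sigma_x=h\|\Pi u_a(1-e_P)e_x\|^2 .
\]
By~\eqref{bessel} with $\Theta=\Pi a-\Pi u_a$, we get
$\sum_x(\sqrt{\sigma_{ax}}-\sqrt{\sigma_x})^2\le Cp\delta f$. Averaging over
$a\in P$ shows that $\sqrt{\sigma_x}$ has variance at most $C\delta f$. Its
mean square is $f-\lambda$, and the claim follows. Hence
$\sum_x\Psi(\sigma_x)\le C\cE$ and $\max_x\pi_x\le z+C\cE$. Now~\eqref{shift}
and $\zeta\le h$ give~\eqref{loss}.

\medskip\noindent\emph{Case 2: $\delta\le\delta_0$ and $K\cap P=\{1\}$.}
Here $K$ is abelian, so its elements have a common fixed point, which we take
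to be $0$. Put $\tilde\Pi=\sum_{a\in H_0}a\otimes c_a$, so that
$\|\Pi-\tilde\Pi\|^2\le C\delta f$. For $x\ne0$, the cosets $aH_x$ with
$a\in H_0$ are disjoint. Therefore
\[
\tilde\sigma=h\|\tilde\Pi(1-e_P)e_x\|^2
=\|\tilde\Pi\|^2-\frac1p\Bigl\|\sum_{a\in H_0}c_a\Bigr\|^2
\]
does not depend on $x\ne0$. The operator $\sum_{a\in H_0}c_a$ is a positive
contraction of trace $\pi_0$, so $0\le f-\tilde\sigma\le C\delta f+\pi_0/p$.
Using~\eqref{bessel} and $\pi_0\le hf$, we get
\begin{equation}\label{others}
\sum_{x\ne0}\bigl(\sqrt{\sigma_x}-\sqrt{\tilde\sigma}\bigr)^2\le Cp\delta f,
\qquad
p\bigl(\sqrt f-\sqrt{\tilde\sigma}\bigr)^2\le Cp\delta f+\frac{2h}p\,\pi_0 .
\end{equation}
In particular, $\max_x\pi_x\le\pi_0+z+C\cE$. Treating $\sigma_x\ge f$ and
$\sigma_x<f$ separately, we see that
\[
\Psi(\sigma_x)\le C\log p\,(\sqrt{\sigma_x}-\sqrt{\tilde\sigma})^2
+C(\sqrt f-\sqrt{\tilde\sigma})^2 .
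\]
For large $A_0$, this gives $\sum_{x\ne0}\Psi(\sigma_x)\le C\cE+\pi_0/20$.

It remains to treat the point $0$. Put
\[
S=\{x\ne0:\pi_x>2f\},\qquad w=\min\bigl(\pi_0,\,u(S\cup\{0\})\bigr).
\]
For $2\le t<\pi_0/f$ we have $\pi(S_t)-u(S_t)\ge\pi_0-w$. Hence $\Psi(\pi_0)$
minus the integral in $\cL$ is at most $f-(1-\log2)\pi_0+w\log h$. Since
$1-\log2-\frac1{20}>\frac14$, we obtain from~\eqref{shift} that
\begin{equation}\label{almost}
\cL+\tfrac14\pi_0\ \le\ C\cE+w\log h+z\log(2+\zeta).
\end{equation}

If $\zeta>1/2$, then $w\le hf\le z/(4\zeta)$. Moreover,
$(\log h)/(4\zeta)+\log(2+\zeta)\le\log h+C$, as one checks separately for
$\zeta\le\sqrt h$ and for $\sqrt h<\zeta\le h$. This gives~\eqref{loss}.

If $\zeta\le1/2$, then by~\eqref{almost} it suffices to show that
$w\le z+Cp\delta f$. On $S$ we have $\sigma_x>3f/2$, and hence
$\pi_x\le C(\sqrt{\sigma_x}-\sqrt{\tilde\sigma})^2$. By~\eqref{others},
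$\pi(S)\le Cp\delta f$. If $|S|\ge h$, then $w\le hf\le\pi(S)$, and we are
done.

Suppose then that $|S|<h$, and let $a$ generate $H_0$. Let $\Pi'$ be the
projection generating the intersection of the right ideals of $\Pi$ and
$a^{-1}\Pi a$. Since $a$ commutes with $\tilde\Pi$, Lemma~\ref{rank} gives
$\tau(\Pi-\Pi')\le C\delta f$. Since $ae_P$ is central, $(\Pi-\Pi')e_P=0$.
By~\eqref{frame}, the subspace $\hat U\cap a^{-1}\hat U=\Pi'E^{\F_p}$
therefore has codimension $p\,\tau(\Pi-\Pi')\le Cp\delta f$ in $\hat U$.

Consider the map $y\mapsto y-ay$ on the vectors of this subspace that are
supported on $S\cup\{0\}$. Its values lie in $\hat U$ and are supported on
$S\cup aS$, so its rank is at most $\pi(S\cup aS)\le2\pi(S)$. A vector $y$ in
its kernel is $H_0$-invariant, and so it is supported at $0$, because $|S|<h$.
Such a $y$ is determined by the constant vector $e_\Gamma y\in\hat U$, so the
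kernel has dimension at most $z$. Altogether,
$u(S\cup\{0\})\le z+Cp\delta f$, as required.
\end{proof}

\section{Asymptotic improvement using products of affine groups}\label{sec5}

Let $A\ge A_0$ be a fixed power of $2$ with $\log(A/2)\ge C_1+13$. For large
$n$, put
\[
y=(\log n)^{10},\qquad k=\Bigl\lfloor\frac{\log n}{300\log y}\Bigr\rfloor,
\qquad\frac1\eps=\lceil A\log2y\rceil,\qquad b=\log y-10,\qquad
\eta=\frac{2k\log y}y .
\]
Note that $k\le y^{1/10}$. We use the following standard consequence of the
linear sieve and the Bombieri--Vinogradov theorem (see~\cite{HR}; one sifts
the numbers $(p-1)/A$ with $p\equiv A+1\bmod2A$). For large $y$, there are at
least $cy/\log^2y$ primes $p\in[y,2y]$ such that $h=(p-1)/A$ is an integer
with no prime factor below $y^{1/5}$. Each such $h$ has at most four prime
factors, and so it shares a factor with at most $4y^{4/5}$ others. We can
therefore choose $k$ of these primes $p_i$ with the $h_i$ pairwise coprime.

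Let $\Gamma_i$, $P_i$, $H_{i,x}$ be the corresponding groups of
Section~\ref{sec4}, and put $G=\prod_i\Gamma_i$. The orders of the $\Gamma_i$
are odd and pairwise coprime, and $|G|\le y^{3k}\le n^{1/100}$. Define
\[
L=\bigotimes_iM_{\Gamma_i},\qquad M_0=(\Z G)^{\eps^{-k}}\oplus L,\qquad
\theta=\sum_ie_{P_i},\qquad \mu=\sum_i\frac1{p_i}.
\]
The two summands of $M_0$ have equal rank, and
$\rk M_0=2\eps^{-k}|G|\le|G|^2$. The group $\prod_iP_i$ acts freely on the
standard basis of $M_0$, so $\tau_{M_0}(\theta)=\mu$.

For a $G$-lattice $M$ and a central self-adjoint $m\in\R G$, let $M[m]$ be $M$
with the inner product $\langle e^m\,\cdot\,,\cdot\,\rangle$. The traces do not
change, and
\[
F_{M[m]}(\Pi)=F_M(\Pi)+\tau_M(\Pi m).
\]
We shall apply Proposition~\ref{transfer} to $M=M_0[b(\theta-\mu)]$, which has
determinant $1$. Each of the $p_i(h_i-1)$ elements of $\Gamma_i\setminus P_i$
has normalized trace $\eps/p_i$ on $M_{\Gamma_i}$. Hence
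\begin{equation}\label{gain}
R(M)\ \ge\ \frac14R(L)\ =\ \frac14\prod_i\Bigl(1+\eps^2\,\frac{h_i-1}{p_i}\Bigr)
\ \ge\ \exp\left(\frac{c\log n}{(\log\log n)^3}\right).
\end{equation}

It remains to verify~\eqref{hyp}. Fix a projection $\Pi\ne0,1$. Write
$\tau_0=\tau_{\Z G}$ and $\|a\|^2=\tau_0(a^*a)$, and put
\[
f=\tau_{M_0}(\Pi),\qquad f_0=\tau_0(\Pi),\qquad
\lambda=\tau_{M_0}(\Pi\theta),\qquad \delta=F_{\Z G}(\Pi)/f_0\ge0 .
\]
By the choice of $A$, we have $\log h_i+C_1\le b-3$. Starting from the good
lattice $\Z$, Proposition~\ref{step} shows by induction that every tensor
product of distinct factors $M_{\Gamma_j}[(b-3)e_{P_j}+1/y]$ is good. Adding
the $i$-th factor last, we get, for $J=H_{i,x}$,
\begin{equation}\label{tensor}
F_L(\Pi)+(b-3)\tau_L(\Pi\theta)+\frac ky\,\tau_L(\Pi)\ \ge\
\frac\eps{8A}\,\tau_i(\Pi e_J),
\end{equation}
where $\tau_i$ is the normalized trace of
$\Z\Gamma_i\otimes\bigotimes_{j\ne i}M_{\Gamma_j}$.

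By~\eqref{frame}, the traces $\tau_0,\tau_i,\tau_L$ agree on multiples of the
central projection $\prod_j(1-e_{P_j})$, and the complement of this projection
is at most $\theta$. Therefore $|f-f_0|\le\lambda$ and
$\tau_i(\Pi e_J)\ge\|\Pi e_J\|^2-2\lambda$. By~\eqref{concave}, we have
$F_{M_0}(\Pi)\ge\frac12\delta f_0+\frac12F_L(\Pi)-\lambda$. Combining this
with~\eqref{tensor} gives
\begin{equation}\label{key}
F_{M_0}(\Pi)+b\lambda+\frac ky\,f\ \ge\
\lambda+\frac{\delta f_0}2+\frac\eps{16A}\|\Pi e_J\|^2 .
\end{equation}
Since $F_M(\Pi)=F_{M_0}(\Pi)+b\lambda-b\mu f$, the left-hand side is at most
$F_M(\Pi)+\eta f$. We consider two ranges of $f$.

\medskip\noindent\emph{If $f\le1-y^{-1/2}$, then $F_M(\Pi)\ge\eta f$.}
Suppose not. Then~\eqref{key} gives $\lambda\le2\eta f$, so that
$f_0=(1+O(\eta))f$. It also gives $\delta=O(\eta)$ and
\begin{equation}\label{small}
\|\Pi e_J\|^2=O(\eta\log y)\,f_0=o(y^{-4/5})\,f_0
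\end{equation}
for every $J=H_{i,x}$. The same bound holds for $J=P_i$, since
$\|\Pi e_{P_i}\|^2\le2\lambda$.

Apply Lemma~\ref{structure} with $\Gamma=G$ and $M'=\Z$. If $K$ is trivial,
then (i) says that $f_0-f_0^2\le C\delta f_0$. Thus $1-f=O(\eta)$, contrary to
our assumption on $f$. So $K$ contains an element of prime order. By
coprimality this element lies in a single $\Gamma_i$, and hence in one of the
subgroups $J=P_i$ or $J=H_{i,x}$. For this $J$,
\[
\frac{\|e_Ke_J\|^2}{\|e_K\|^2}=\frac{|K\cap J|}{|J|}\ \ge\ y^{-4/5}.
\]
In (ii) we have $u_a=\pm1$. As $|K|$ is odd, every element of $K$ is a square
in $K$, and so $\|\Pi a-\Pi\|^2\le C\delta f_0$ for all $a\in K$. Averaging
over $K$ and using (i), we obtain $\|\Pi-\gamma e_K\|^2\le C\delta f_0$, where
$\gamma=\sum_{a\in K}c_a$. Therefore
$\|\Pi e_J\|\ge(y^{-2/5}-O(\sqrt\eta))\sqrt{f_0}$, which
contradicts~\eqref{small}.

\medskip\noindent\emph{If $f>1-y^{-1/2}$, then $F_M(\Pi)\ge1-f$.}
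Put $\Pi'=1-\Pi$, $f'=1-f$, and $\lambda'=\mu-\lambda$. Since $M_0$ is
integral and unimodular, $D_{M_0}(\Pi)$ and $D_{M_0}(\Pi')$ have a common
value $D$. Inequality~\eqref{key} for $\Pi'$ yields
\begin{equation}\label{first}
D\ \ge\ \tfrac12f'\log y-\lambda'\log y-\eta f' .
\end{equation}

For a second bound, let $m=\sum_i\log(p_i+1)\,e_{P_i}$, so that
$e^m=\prod_i(1+p_ie_{P_i})$. The matrix of $1+p_ie_{P_i}$ on $\Z P_i$ is a Gram
matrix of the root lattice $A_{p_i}$. Thus $M_0[m]$ is an orthogonal sum of
copies of $\bigotimes_iA_{p_i}$, and its isometry group acts irreducibly. In
any lattice, among the nonzero sublattices minimizing $(\log\det)/\rk$, there
is one that contains all the others~\cite{Grayson}. It is preserved by all
isometries, and so here it is the whole lattice. Consequently
$D+\tau_{M_0}(\Pi m)\ge f\,\tau_{M_0}(m)$, that is,
\begin{equation}\label{second}
D\ \ge\ \tau_{M_0}(\Pi'm)-f'\tau_{M_0}(m)\ \ge\ \lambda'\log y-\eta f' .
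\end{equation}
Averaging~\eqref{first} and~\eqref{second} with weights $5/\log y$ and
$1-5/\log y$, we get $D\ge b\lambda'+2f'$. Hence
$F_M(\Pi)\ge D-b\lambda'-\phi(1-f')\ge f'$.

\medskip
Both $f$ and $1-f$ are at least $1/(2|G|)$, because half of $M_0$ is regular.
So in either range $F_M(\Pi)\ge|G|^{-2}$. Since $D_L\ge0$, we also have
$F_M(\Pi)\ge(\log\hgt\Pi)/(2|G|)-1$. Averaging these two bounds, with weight
$|G|^{-2}/4$ on the second, establishes~\eqref{hyp}.
Proposition~\ref{transfer} and~\eqref{gain} now prove Theorem~\ref{main}, the
factor $(\log n)^{-4}$ being absorbed by a smaller choice of $c$.

Two of the three powers of $\log\log n$ in the theorem come from the
restriction $\eps\le c/\log p$. The third is inherent in the construction:
each factor multiplies $R$ by at most $2$, and $k$ groups of pairwise coprime
orders have a product of order at least $k!$. Whether
$\Delta_n\ge n^{2+c}\,2^{-n}$ for some fixed $c>0$ remains open.

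\end{document}
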